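\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Oligomorphic permutation groups with at most exponential profile come from trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textbf{profile} of a permutation group counts its orbits on $n$-subsets. The closed groups with polynomial profile were classified by Falque and Thiéry, and Bodor extended the classification up to the threshold $2^n$.

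We treat the whole exponential range. Call a group \textbf{arboreal} if it is built from the trivial group by direct products and by an explicit operation, the tree iteration. We prove that a closed group has at most exponential profile if and only if it contains an arboreal group. The arboreal groups are exactly the extremely amenable groups in this range, and each lies in finitely many closed groups. Thus every $\omega$-categorical structure of at most exponential growth has a finitely bounded homogeneous Ramsey expansion taken from an explicit list. Moreover, Ramsey classes of at most exponential growth are completely classified, and their generating series are algebraic.

The proof uses indiscernible sequences, tree decompositions of finite structures, and canonical functions.
\end{abstract}

\section{Introduction}

For a group $G$ of permutations of a countably infinite set $E$, write $\varphi_G(n)$ for the number of orbits on $n$-subsets. The function $\varphi_G$ is the \textbf{profile} of $G$, and $G$ is \textbf{oligomorphic} if all its values are finite. Taking the closure of $G$ for pointwise convergence does not change the profile, so we consider closed groups only. The closed oligomorphic groups are the automorphism groups of $\omega$-categorical structures.

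Since the work of Cameron and Macpherson~\cite{Cam90,Mac85}, one expects a slowly growing profile to force a simple structure. Cameron found the five groups with profile $1$. Falque and Thiéry proved that a group with polynomial profile has a Cohen-Macaulay orbit algebra~\cite{FT18}, and went on to classify these groups~\cite{FT20}. Building on work of Lachlan, Simon and Braunfeld~\cite{Lac,Sim,Bra}, Bodor classified the groups whose profile is not bounded below by $2^n/p(n)$ for any polynomial $p$~\cite{Bod}. All these groups are assembled from finite groups and copies of the rational line. Beyond this threshold new examples appear, starting with the local order and Cameron's treelike objects~\cite{Cam87}. This leads to the following problem.

\begin{problem}[{Braunfeld~\cite[Problem~3, first part]{Bra}}]
Classify the $\omega$-categorical structures whose profile is bounded by $c^n$ for some $c$.
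\end{problem}

We show that trees account for all of them. In Section~\ref{ss.iteration} we define the \textbf{tree iteration} of finitely many permutation groups, which stacks copies of their domains into a dense tree. A group is \textbf{arboreal} if it is obtained from the trivial group on one point by finitely many direct products and tree iterations.

\begin{theorem}[Main Theorem]\label{thm.main}
Let $G$ be a closed permutation group on a countably infinite set $E$.
\begin{enumerate}
\item The profile of $G$ is bounded by an exponential if and only if $G$ contains an arboreal group on $E$.
\item The group $G$ is arboreal if and only if it is extremely amenable and its profile is bounded by an exponential.
\item An arboreal group on $E$ lies in finitely many closed groups, each of which is the automorphism group of a finitely bounded homogeneous structure.
\end{enumerate}
\end{theorem}

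Here \textbf{finitely bounded} means that the language is finite and relational, and that the age is defined by finitely many forbidden substructures. By~\cite{KPT}, part~(2) lists, up to the choice of language, all Fraïssé classes of relational structures that have the Ramsey property and at most exponential growth. For general groups, parts~(1) and~(3) give a classification up to a finite ambiguity; we do not list the supergroups of each arboreal group.

\begin{corollary}\label{cor.main}
Every $\omega$-categorical structure with at most exponential profile is a reduct of a finitely bounded homogeneous Ramsey structure. Up to isomorphism, there are countably many closed groups with at most exponential profile. If such a group $G$ is extremely amenable, then $\sum_n\varphi_G(n)z^n$ is algebraic.
\end{corollary}

The model for the Main Theorem is Rosenstein's construction of the $\omega$-categorical linear orders by sums and shuffles~\cite{Ros}. Their groups are extremely amenable~\cite{DGMR}, and $\omega$-categorical trees are described in~\cite{Bar}. In those results the order or the tree is given, whereas our main task is to produce it. We start from the theorem of Braunfeld and Laskowski that an exponential bound implies monadic NIP~\cite{BL}, and we use the bound in no other way. Our treatment of finite subsets is related to recent work on labelled well-quasi-ordered classes of graphs: Duron, Mählmann and Toruńczyk bound their clique-width through monadic NIP~\cite{DMT}, and Dumas and Lopez analyse the resulting decompositions~\cite{DL}. Here the arity is not bounded in advance, and the tree must be invariant under an oligomorphic group. For this last point we adapt arguments of Pouzet~\cite{Pou} and of Mottet and Pinsker~\cite{MP}.

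Section~\ref{s.prelim} collects the quoted results and defines arboreal groups. Section~\ref{s.trees} settles the case of groups that act suitably on a binary tree. In Section~\ref{s.split} we show that a long indiscernible sequence cuts a structure of at most exponential growth into definable, nearly independent pieces. Section~\ref{s.finite} uses these pieces to embed all finite subsets in one arboreal structure, up to a given arity. Section~\ref{s.super} deals with supergroups, and Section~\ref{s.proof} removes the restriction on the arity and proves the Main Theorem.

\section{Preliminaries}\label{s.prelim}

\subsection{Types}

Given a closed oligomorphic group $G$, we view $E$ as a structure $M$ with one relation for each orbit on tuples. Types of finite tuples are then orbits, and a relation that is invariant over a finite set is definable over it. We work in a large saturated elementary extension $\MM$ of $M$, and write $x\equiv_Yy$ for equality of types over $Y$. A sequence is \textbf{endless} if it is non-empty and has no first or last entry.

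For finite $B$, we write $x\approx_By$ if $x$ and $y$ are joined by a finite chain in which consecutive tuples lie on a common endless $B$-indiscernible sequence. This is equality of Lascar strong types. It is a bounded invariant equivalence relation, so it has finitely many classes on tuples of each length.

\begin{theorem}[{Braunfeld and Laskowski~\cite[Theorems~1.1 and~1.2]{BL}}]
If the profile of $G$ is bounded by an exponential, then $M$ is monadically NIP, and hence has the following properties.
\begin{itemize}
\item[\rm(D)] Of two mutually indiscernible sequences, one is indiscernible over any given point.
\item[\rm(T)] An endless sequence that is indiscernible over each point of a set $Y$ is indiscernible over $Y$.
\end{itemize}
\end{theorem}

The entries of these sequences may be tuples. By~(T), both properties persist when constants are added.

\subsection{Extremely amenable groups}

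A topological group is \textbf{extremely amenable} if each of its continuous actions on a non-empty compact space has a fixed point. Such a group has no proper closed subgroup of finite index. The property passes to products, to closures of continuous images, and to open subgroups~\cite{KPT,BPT}. The group of a Fraïssé limit is extremely amenable if and only if its age has the Ramsey property for colourings of embeddings~\cite{KPT}. This property and joint embedding imply amalgamation~\cite{Nes}.

Given permutation groups $K$ on $N$ and $H$ on $N'$, a map $N\to N'$ is \textbf{canonical} if it sends $K$-conjugate tuples to $H$-conjugate tuples.

\begin{theorem}[Bodirsky, Pinsker and Tsankov~\cite{BPT,BP}]\label{thm.canon}
Let $N$ be countable, $K$ extremely amenable and $H$ oligomorphic. For every $f:N\to N'$, the pointwise closure of $HfK$ contains a canonical map.
\end{theorem}

For $L\subseteq N$, we denote by $K[L]$ the group of permutations of $L$ that keep each tuple in its $K$-orbit.

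\subsection{Tree iteration and examples}\label{ss.iteration}

Take finitely many closed oligomorphic groups $K_i$ on non-empty countable sets $D_i$. The index $i$ is a \textbf{kind}, and the elements of $D_i$ are \textbf{ports}. Split each $D_i$ into two invariant subsets, the \textbf{atoms} and the \textbf{holes}. We require that there be at least one atom, and that
\begin{equation}\label{eq.jep}
\text{some $D_i$ has at least two holes, or at most one $D_i$ has none.}
\end{equation}

Terms are defined recursively. A \textbf{term} consists of a non-empty finite subset of some $D_i$, other than a single hole, together with a term attached to each hole of this subset. The subset is the \textbf{root}, and the occurrences of atoms are the \textbf{leaves}. An isomorphism applies an element of $K_i$ to the root and isomorphisms to the attached terms.

To \textbf{restrict} a term to a non-empty set of leaves, delete the ports that lead to none of them. Then replace each subterm whose root has become a single hole by the term attached to that hole. An embedding is an isomorphism onto a restriction, regarded as a map on leaves. Terms thus form a hereditary class of finite structures, with finitely many of each size up to isomorphism. Condition~\eqref{eq.jep} is equivalent to joint embedding: either two terms can be attached to two holes, or all terms are chains and can be concatenated, merging their last roots if these belong to the kind without holes.

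\begin{definition}
If the terms form an amalgamation class, the automorphism group of its Fraïssé limit is the \textbf{tree iteration} of the $K_i$. The \textbf{arboreal} groups form the smallest class that contains the trivial group on one point and is closed under isomorphisms, tree iterations, and direct products acting on disjoint unions.
\end{definition}

\begin{examples}
A single kind with one atom and one hole gives $\Aut(\QQ,<)$. More generally, adding one fixed hole to the domain of $K$ gives $K\wr\Aut(\QQ,<)$. Two kinds, each with one atom and one hole, give the rational line with two dense colours, of which the local order is a reduct.

Now take one kind consisting of an atom, and another consisting of two holes with the trivial group. The terms are the plane binary trees, and the profile is given by the Catalan numbers. Replacing the two holes by $\QQ$, with the group $\Aut(\QQ,<)$, gives plane trees with arbitrary branching.
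\end{examples}

\begin{proposition}\label{prop.ramsey}
If the $K_i$ are extremely amenable, their tree iteration exists and is extremely amenable. Hence arboreal groups are extremely amenable.
\end{proposition}

\begin{proof}
We prove the Ramsey property for colourings of the embeddings of a term $a$, by induction on its number of leaves. Given terms $b_1,b_2$, we seek a term in which every colouring by $\{1,2\}$ yields, for some $e$, a copy of $b_e$ where all embeddings of $a$ have colour $e$. By a second induction and joint embedding, one term $c$ does this for all pairs obtained by replacing $b_1$ or $b_2$ by one of its attached terms.

An embedding of $a$ either maps root to root, or has its image in one attached term. Suppose that a coloured term has a root containing that of $b_e$, has $c$ attached to every hole, and gives colour $e$ to all root-to-root embeddings of $a$. Then we are done. Indeed, either one copy of $c$ contains a suitable $b_{3-e}$, or each attached term of $b_e$ can be found in colour $e$ at the corresponding hole.

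If the roots of $a$ and of some $b_e$ have different kinds, such a term exists trivially. Otherwise, let $S\subseteq D_i$ be the union of the roots of $b_1$ and $b_2$. Choose a finite $S^*\subseteq D_i$ in which every colouring of the embeddings of the root of $a$ is constant on a translate of $S$. Attach a very large term to each hole of $S^*$. Apply the first induction hypothesis and the product Ramsey theorem, once for each embedding of the root of $a$ in $S^*$. This shrinks the attached terms to copies of $c$ so that the colour of a root-to-root embedding depends only on its effect on the root. A translate of $S$ now gives the required term.
\end{proof}

\begin{lemma}\label{lem.wqo}
Let $K$ be arboreal on $N$, and let $Q$ be a well-quasi-order. The finite subsets of $N$ with labels in $Q$ are well-quasi-ordered under label-increasing restrictions of elements of $K$.
\end{lemma}

\begin{proof}
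We use induction on the construction of $K$; only iterations need an argument. Following Nash-Williams~\cite{NW}, take a minimal bad sequence of labelled terms. By minimality, the terms attached to their roots form a well-quasi-order $Q'$. Regard each root as labelled by $Q\sqcup Q'$. By induction, some root embeds in a later one. This gives an embedding of terms, a contradiction.
\end{proof}

The next lemma is an instance of an argument of Pouzet~\cite{Pou}.

\begin{lemma}\label{lem.generic}
Let $K$ be arboreal on $N$, and let $L_0\subseteq N$. There is $L\subseteq N$ that realizes the same $K$-orbits of finite sets as $L_0$ and for which $K[L]$ is oligomorphic.
\end{lemma}

\begin{proof}
Consider the pairs $(F,x)$, where $F$ is finite and has a translate in $L_0$, and $x\in F^n$. For each $n$ they are well-quasi-ordered, so they form a finite union of maximal ideals (directed lower sets). Each pair has an extension that is \emph{decided}, in the sense that it lies in only one maximal ideal. All extensions of a decided pair stay in that ideal, and can be extended further to absorb any given member of it.

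We can therefore build an increasing union $L=\bigcup F_m$ such that, for every tuple $x$ of $L$, including the empty one, some $(F_m,x)$ is decided and the pairs that embed in $(L,x)$ form a maximal ideal $J(x)$. Suppose that $J(x)=J(x')$, and let $c\in L$. Embed a decided pair $(F_m,xc)$ in $L$ by a map sending $x$ to $x'$. The image $c'$ of $c$ satisfies $J(x'c')=J(xc)$. By back-and-forth, $x$ and $x'$ are $K[L]$-conjugate.
\end{proof}

\section{Case of a group acting on a binary tree}\label{s.trees}

A \textbf{binary tree} on a non-empty countable set $N$ is a family of subsets, called \textbf{nodes}, any two of which are nested or disjoint. Each node is split into a left and a right \textbf{half}, both non-empty. We require that distinct points $x,y$ lie in a smallest node $x\wedge y$, and that $x\wedge y=v$ exactly when $x$ and $y$ lie in different halves of $v$. A \textbf{vertex} is a node or a singleton.

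\begin{definition}
A \textbf{tree group} is a closed oligomorphic group $K$ that preserves a binary tree, including left and right, and has the following \textbf{independence property}. If $g\in K$ fixes a node $v$ and $C$ is a half of $v$, then the permutation equal to $g$ on $C$ and to the identity elsewhere lies in $K$.
\end{definition}

This is a version of the independence property of Tits~\cite{Tits}. It implies that, for vertices $u\subsetneq v\subsetneq w$, the orbit of $(u,v,w)$ is determined by those of $(u,v)$ and $(v,w)$.

\begin{lemma}\label{lem.tree}
Let $K$ be a tree group on $N$.
\begin{enumerate}
\item The orbit of a tuple is determined by the orbits of its triples, and the profile is bounded by an exponential.
\item For non-empty $L\subseteq N$, the group $K[L]$ is a tree group whenever it is oligomorphic.
\item The diagonal action of $K$ on $N\times\{1,\dots,n\}$ is a tree group.
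\end{enumerate}
Furthermore, every arboreal group is a tree group.
\end{lemma}

\begin{proof}
(1) A finite set spans a finite plane binary tree. Label each edge by the orbit of its pair of vertices; this orbit is determined by that of three points of the set. Two sets of size at least $2$ with the same labelled tree are conjugate: match the top nodes, and then match children using elements supported in halves. There are finitely many labels.

(2) Use the traces on $L$ of the nodes $x\wedge y$ with $x,y\in L$. Suppose that $g\in K[L]$ fixes such a trace. On any finite set containing $x$ and $y$, it agrees with an element of $K$ that fixes $x\wedge y$, and independence applies to that element.

(3) Put a fixed finite tree on each fibre.

For a direct product, add a top node. For an iteration, replace each root in a term by the finite tree spanned by its ports. This is compatible with embeddings, so it defines an invariant binary tree on the limit. Let $g$ fix $x\wedge y$, and let $F\ni x,y$ be finite. In the term of $F\cup gF$, this node comes from a node $v$ of some $D_i$, at one root. The isomorphism $F\to gF$ acts at this root by an element of $K_i$ that fixes $v$. Restrict that element to one half of $v$, keep the isomorphisms of the terms attached in this half, and use the identity elsewhere. The result is an isomorphism of terms, which proves independence.
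\end{proof}

\begin{proposition}\label{prop.rosenstein}
Every tree group on $N$ contains an arboreal group on $N$. An extremely amenable tree group is arboreal.
\end{proposition}

\begin{proof}
We use induction on the number of orbits of $K$ on pairs of nodes $u\subseteq v$. If there is no node, then $N$ is a point. If $N$ is a node, then $K$ is the direct product of its restrictions to the two halves, and the induction applies to them. Otherwise, Ramsey's theorem gives a cofinal chain of nodes $w_1\subsetneq w_2\subsetneq\cdots$ whose increasing pairs all lie in one orbit $e$.

\emph{A subgroup of finite index.} Let $K^c$ consist of the elements supported in some node, and let $K'$ be its closure. For a vertex $u$, the orbit of $(u,w_n)$ is eventually constant; call it $\gamma(u)$. Given $g\in K$, choose an orbit $o$ equal to $\gamma(g^{-1}w_m)$ for infinitely many $m$. The triples $u\subsetneq w_m\subsetneq gw_n$ show that $\gamma(g^{-1}u)$ is determined by $\gamma(u)$ and $o$. So $\gamma$ has finitely many translates.

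Suppose that $g$ stabilizes $\gamma$, and let $u$ be a node. For large $n$, some $h\in K$ supported in $w_n$ satisfies $hu=gu$. Applying independence to $h^{-1}g$, we see that $g$ agrees on $u$ with an element of $K^c$. Hence $K'$ contains the stabilizer of $\gamma$, and has finite index.

\emph{Blocks and ports.} Call a pair of vertices $u\subseteq v$ \emph{long} if $u\subseteq w\subsetneq w'\subseteq v$ for some $(w,w')\in e$, and \emph{short} otherwise. Every pair in $e$ can be subdivided into two pairs in $e$. Hence, for $u\subseteq u'\subseteq v$, the pair $(u,v)$ is short exactly when $(u,u')$ and $(u',v)$ are. It follows that forming short pairs with a common upper bound is an invariant equivalence relation on vertices, with convex classes. We call its classes \emph{blocks}.

Let $\beta$ be a block. On the union of its vertices, the relation ``$x=y$ or $x\wedge y\notin\beta$'' is an equivalence relation. Its classes are the ports of $\beta$. The singletons that belong to $\beta$ are ports, which we call atoms; the other ports are holes. We claim that every hole $H$ has the following property:
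\begin{quote}
$(*)$ Every finite set has a $K'$-translate in $H$, and $K'$-conjugate tuples of $H$ are conjugate by an element of $K^c$ supported in $H$.
\end{quote}
Let $F\subseteq H$ be finite and non-empty. The smallest vertex containing $F$ forms a long pair with a vertex of $\beta$. Subdividing, we find $(z_1,z_2)\in e$ with $F\subseteq z_1$ and $z_2\subseteq H$. This pair starts a translate $(z_n)$ of the chain $(w_n)$. For $n\geq2$, the triples $(z_1,z_n,z_{n+1})$ and $(z_1,z_2,z_{n+1})$ are conjugate. So some $g_n\in K^c$ maps $z_n$ onto $z_2$ and fixes $z_1$ pointwise. For large $n$, it moves a given finite set into $H$, and conjugates a given element of $K^c$ to one supported in $H$. Taking $F$ to contain the two tuples proves $(*)$.

\emph{The iteration.} Choose representatives $\beta_i$ of the $K'$-orbits of blocks. Let $D_i$ be the set of ports of $\beta_i$. Let $K_i$ and $\widehat K_i$ be the closures of the groups induced on $D_i$ by the stabilizers of $\beta_i$ in $K'$ and in $K$. Identify the ports of any other block with some $D_i$ by an element of $K'$.

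Assign a term to each non-empty finite $F\subseteq N$ as follows. Take the block of the smallest vertex containing $F$. The root is the set of its ports that meet $F$, and the term of $F\cap H$ is attached to each hole $H$ of the root. This assignment commutes with restriction. By $(*)$ and induction on the number of leaves, every term occurs, and tuples with isomorphic terms are $K'$-conjugate. Thus $K'$ is the tree iteration of the $K_i$.

The nodes of $\beta_i$ form a binary tree on $D_i$, for which $\widehat K_i$ is a tree group. Its orbits on nested pairs of nodes correspond to distinct $K$-orbits other than $e$. By induction it contains an arboreal group $A_i$. Since $A_i$ is extremely amenable and $K_i$ has finite index in $\widehat K_i$, we have $A_i\leq K_i$.

An embedding of terms for the $K_i$ becomes an embedding for the $A_i$ once the roots in its target are translated by suitable elements of the $K_i$. So the limit for the $A_i$ also has the extension property for the $K_i$. Therefore $K'$ contains the tree iteration of the $A_i$.

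Finally, if $K$ is extremely amenable, then $K'=K$. The groups $K_i=\widehat K_i$, or the two factors when $N$ is a node, are then extremely amenable, hence arboreal by induction.
\end{proof}

\section{Splitting along an indiscernible sequence}\label{s.split}

In this section and the next, the profile of $G$ is bounded by an exponential.

\subsection{Places}

A \textbf{line} is an indiscernible sequence $I=(a_t)_{t\in\RR}$ of distinct points of $\MM$. We write $I_J$ for its restriction to $J\subseteq\RR$, and $+$ for concatenation. A \textbf{run} (over $Y$) is a finite increasing tuple of a line (indiscernible over $Y$). By Ramsey's theorem and compactness, every large enough finite set contains a run of a given length.

A real number $u$ is a \textbf{place} of a point $c$ in $I$ if there is no open interval $J\ni u$ for which $I_J$ is indiscernible over $c$.

\begin{lemma}\label{lem.place}
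A point has at most one place in $I$. If an open interval $J$ contains no place of a point of $Y$, then $I_J$ is indiscernible over $Y\cup I_{\RR\setminus J}$.
\end{lemma}

\begin{proof}
Disjoint intervals are mutually indiscernible, so (D) gives uniqueness. For the second claim, by (T) it suffices to show that $I_J$ is indiscernible over each $c\in Y$. Each index in $J$ has a neighbourhood that is indiscernible over $c$, and hence, by (T), over $c$ and the rest of $I$. So the type over $c$ of an increasing tuple of $I_J$ is a locally constant function of its indices. These range over a connected space.
\end{proof}

In particular, if $x$ is a finite tuple and $\alpha$ is an increasing bijection of $\RR$ that fixes the places of its entries, then some automorphism fixes $x$ and sends each $a_t$ to $a_{\alpha(t)}$. If $c$ has place $u$, the type over $c$ of an increasing tuple depends only on its \textbf{pattern}, that is, on the numbers of its indices before $u$, at $u$, and after $u$.

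For $s<t$, say that $c$ \textbf{separates} $s$ from $t$ if $ca_s$ and $ca_t$ have different types over $I_{\RR\setminus[s,t]}$. Then $c$ has a place in $[s,t]$, and witnessing parameters can be taken in any two open intervals, one on each side of $[s,t]$. If $c$ has place $u$ and $s<u<t$, a comparison of patterns gives the following.
\begin{itemize}
\item[(a)] If $c$ does not separate $s$ from $t$, then $I_{\RR\setminus\{u\}}$ is indiscernible over $c$.
\item[(b)] If $c$ does not separate $u$ from $t$, then $I_{[u,\infty)}$ is indiscernible over $cI_{(-\infty,u)}$; and symmetrically.
\item[(c)] The point $c$ separates $s$ from $u$, or $u$ from $t$.
\end{itemize}

The next two lemmas replace infinite sequences by an absolute number of points. They are what allows us to handle an infinite language.

\begin{lemma}\label{lem.six}
Two lines that are indiscernible over $Y$ and agree at six indices have the same type over $Y$. Consequently, if a line is indiscernible over $y$ and over $y'$, and these tuples have the same type over six of its entries, then they have the same type over the line.
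\end{lemma}

\begin{proof}
Name the points of $Y$. Let the lines $I$ and $I'$ share $a_1,\dots,a_6$. By extracting from the two ends of $I'$, we find lines $S_0,S_1$, each indiscernible over $I$, such that $S_0+(a_1,\dots,a_6)+S_1$ is indiscernible and its increasing tuples have the types of those of $I'$. The points of $S_0S_1$ have at most two places in $I$ altogether. Some open interval $J$ avoids these places and contains two shared indices. Hence $S_0+(b_1,b_2)+S_1$ is indiscernible for every increasing pair in $I_J$.

We show by induction on $n$ that the same holds for every increasing tuple $(b_1,\dots,b_n)$ of $I_J$; this proves the first claim. It suffices to show that $b_n+S_1$ is indiscernible over $S_0b_1\cdots b_{n-1}$.

If $I'$ is totally indiscernible, then $S_0+b_n+S_1$ is indiscernible over each $b_i$ with $i<n$, and (T) concludes. Otherwise, there are finite tuples $l$ in $S_0$ and $r$ in $S_1$ such that exchanging two entries placed between $l$ and $r$ changes the type. Extend $S_0+(b_{n-1},b_n)+S_1$ to a line, and take $d\in S_0$ after $l$. For $i<n-1$, the tuples $(l,d,b_i,r)$ and $(l,b_{n-1},b_i,r)$ have different types. So $b_i$ has a place in this line, at or before $b_{n-1}$. Apply Lemma~\ref{lem.place} to the part after $b_{n-1}$.

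For the second claim, compare the line with its image under an automorphism that fixes the six entries and sends $y'$ to $y$.
\end{proof}

\begin{lemma}\label{lem.definable}
Suppose that two lines $I,I'$ agree at $s<t$, at twenty indices before $s$, and at twenty indices after $t$. Then the same points separate $s$ from $t$ in $I$ and in $I'$.
\end{lemma}

\begin{proof}
Let $c$ separate $s$ from $t$ in $I'$, and let $S$ be the part of $I'$ after all these indices. It is indiscernible over $c$ and the shared points. Replacing $I'$ by a conjugate over these, we may assume that $S$ is indiscernible over $I$.

Let $Y$ consist of $c,a_s,a_t$, the twenty shared points on the right, and $S$. In $I$, it has at most two places before $s$. So some open interval $J\subseteq(-\infty,s)$ avoids them and contains six shared indices. Both $I_J$ and $I'_J$ are indiscernible over $Y$. By Lemma~\ref{lem.six}, we may conjugate $I'$ over $Y$ so that $I'_J=I_J$.

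Next choose an open interval $J'\subseteq(t,\infty)$ that contains six shared indices and no place of $c$ in $I$. Both $I_{J'}$ and $I'_{J'}$ are indiscernible over $ca_sa_tI_J$, so they have the same type over it. Separation in $I'$ is witnessed in $J\cup J'$, and therefore it also holds in $I$.
\end{proof}

\subsection{Frames}

A \textbf{frame} $p=(b;a_0,\dots,a_m)$ is a run of length $m+41$, where $b$ collects its first twenty and its last twenty entries. A line \textbf{carries} $p$ if it has these entries at the indices $-20,\dots,m+20$. For $0\leq i<j\leq m$, put $p_{ij}=(b;a_i,\dots,a_j)$ and
\[
W_{ij}=\{c\in\MM : c\text{ separates $l$ from $l+1$ for some integer $l$ with $i\leq l<j$}\}.
\]
By Lemma~\ref{lem.definable}, this set does not depend on the line carrying $p$. Moreover, $W_{l,l+1}$ depends only on $(b,a_l,a_{l+1})$, and does so equivariantly.

\begin{lemma}\label{lem.clear}
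If a small set $Y$ is disjoint from $W_{ij}$, then in some line carrying $p$ no point of $Y$ has a place in $(i-\frac12,j+\frac12)$.
\end{lemma}

\begin{proof}
By compactness we may take $Y$ finite, and up to reindexing it suffices to avoid $[i,j]$. Choose $I$ so that as few points of $Y$ as possible have a place in $[i,j]$. Suppose that $y\in Y$ has place $u\in[i,j]$. By (c), $u$ is not an integer strictly between $i$ and $j$.

If $u$ is not an integer, delete an interval $[u-\varepsilon,u+\varepsilon)$ that contains no integer. What remains is a line in which $y$ has no place, by (a), and no other point has acquired a place in $[i,j]$.

If $u=i$, use (b) to insert just before $a_i$ a segment $D$ of order type $[0,1)$, such that $D+I_{[i,\infty)}$ is indiscernible over $yI_{(-\infty,i)}$. In the new line, $y$ has no place in $[i,j]$. A point $z$ that had none there could only acquire the place $i$. But all patterns at $i$ occur in an interval of $I$ that is indiscernible over $z$. The new line would then be indiscernible over $z$, which is absurd.

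The case $u=j$ is symmetric. Each case contradicts the choice of $I$.
\end{proof}

\begin{proposition}\label{prop.split}
The sets $W_{ij}$ have the following properties.
\begin{enumerate}
\item $W_{ij}$ is definable over $p_{ij}$, and meets $p$ in $\{a_i,\dots,a_j\}$. It is disjoint from $W_{i'j'}$ if $j<i'$.
\item The tuple $(a_i,\dots,a_j)$ is a run over every small set disjoint from $W_{ij}$.
\item An endless $p_{ij}$-indiscernible sequence of tuples outside $W_{ij}$ is indiscernible over $W_{ij}$. Hence tuples outside $W_{ij}$ that are equivalent under $\approx_{p_{ij}}$ have the same type over $W_{ij}$.
\item If $x$ is a finite tuple in $W_{ij}$ and $y$ is one outside it, there is $y'\equiv_xy$ outside $W_{0m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), note that $W_{ij}$ is invariant over $p_{ij}$ and that its points have their places in $[i,j]$. Item (2) follows from Lemma~\ref{lem.clear}. Put $J=(i-\frac12,j+\frac12)$.

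(3) Suppose that such a sequence $C$ is not indiscernible over some $c\in W_{ij}$. Choose a line $I$ carrying $p$ with $I_J$ indiscernible over $C$. Extract from $C$ a sequence $C'$ that is indiscernible over $I$. Then $I_J$ and $C'$ are mutually indiscernible. Since $C'\equiv_{p_{ij}}C$, the sequence $C'$ is not indiscernible over some $c'\in W_{ij}$. Neither is $I_J$, because $c'$ has a place in $[i,j]$. This contradicts (D). Now apply (T).

(4) Choose the line by Lemma~\ref{lem.clear} for $y$. Take an increasing bijection $\alpha$ that is the identity on $[i,j]$ and satisfies $\alpha(J)\supseteq[0,m]$. Let $y'$ be the image of $y$ under an automorphism that fixes $x$ and sends $a_t$ to $a_{\alpha(t)}$. Its entries have no place in $[0,m]$.
\end{proof}

A first consequence is that strong types of points are controlled by boundedly many parameters at a time.

\begin{lemma}\label{lem.local}
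There is $n_0$ with the following property. If $A$ is finite, and two points satisfy $c\approx_Bc'$ for all $B\subseteq A$ with $|B|\leq n_0$, then $c\approx_Ac'$.
\end{lemma}

\begin{proof}
By induction, we may assume that $A$ is large and that $c\approx_Bc'$ for all proper subsets $B$. Take a frame in $A$ with $m=20$. One of $W_{0,6}$, $W_{7,13}$ and $W_{14,20}$ contains neither $c$ nor $c'$; call it $V=W_{i,i+6}$. Put $q=(a_i,\dots,a_{i+6})$, let $q^-$ be its first six entries, and put $y=A\setminus V$.

Suppose that $A\cap V\neq q$. Then $c\approx_{yq}c'$. The sequences witnessing this lie outside $V$, which is definable over $yq$. By Proposition~\ref{prop.split}(3) and (T), they are indiscernible over $A$.

Suppose that $A\cap V=q$. Then $c\approx_{yq^-}c'$, and the witnessing sequences lie outside $W_{i,i+5}$. So $q^-$ lies on a line $I$ that is indiscernible over $ycc'$ and all these sequences. By Lemma~\ref{lem.six}, each of them is indiscernible over $yI$. Hence $c\approx_{yq^-a}c'$ for an entry $a$ of $I$ after $q^-$. Both $q^-a$ and $q$ are runs over $ycc'$, so Lemma~\ref{lem.six} gives $q^-a\equiv_{ycc'}q$. Thus $c\approx_Ac'$.
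\end{proof}

\section{Decomposing finite subsets}\label{s.finite}

Fix $k\geq2$. The aim of this section is the following result.

\begin{proposition}\label{prop.embed}
There is an arboreal group $K$ on a set $N$ such that every finite $A\subseteq E$ has an injection into $N$ for which $k$-tuples with $K$-conjugate images are $G$-conjugate.
\end{proposition}

\subsection{Colours and rank}

A \textbf{partial tuple} is a map defined on a non-empty subset of $\{1,\dots,k\}$. Let $X\subseteq A\subseteq\MM$. Two partial tuples $x,x'$ of $X$ with the same domain have the same \textbf{colour} in $X$, relative to $A$, if $x\cup y$ and $x'\cup y$ have the same type whenever $y$ is empty or is a partial tuple of $A\setminus X$ with disjoint domain. Let $C(X)$ be the set of colours. Its size is the \textbf{rank} of $X$.

An inclusion $X\subseteq X'$ induces a map $C(X)\to C(X')$. More generally, take partial tuples with disjoint domains, lying in disjoint subsets of $X'$. Their colours in these subsets determine the colour of their union in $X'$, as one sees by replacing them one at a time. Below, ``bounded'' means bounded in terms of $G$ and $k$.

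\begin{lemma}\label{lem.rank}
The rank of $W_{0m}$ relative to $\MM$ is bounded, independently of the frame and of $m$.
\end{lemma}

\begin{proof}
For $m\leq2k$ there are finitely many types of frames, and Proposition~\ref{prop.split}(3) applies. For larger $m$, take finitely many partial tuples of distinct colours, and a finite set $Y\supseteq b$ outside $W_{0m}$ that distinguishes them. Each lies in the union of at most $k$ sets $W_{l,l+1}$. Since $(a_0,\dots,a_m)$ is a run over $Y$, each can be moved into $W_{0,2k}$ by an automorphism fixing $Y$. The images are still distinguished by $Y$.
\end{proof}

\begin{lemma}\label{lem.pump}
Let $\theta$ be a monadic second-order sentence whose symbols are the $G$-orbits of $k$-tuples and some unary predicates. Every large enough finite subset of $E$ that satisfies $\theta$, for some choice of the predicates, has a proper induced substructure satisfying $\theta$.
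\end{lemma}

\begin{proof}
Take a long frame in the given set $A$. Equip $P_i=A\cap W_{0i}$ with the predicates and with one relation for each colour of $W_{0m}$. This language has bounded size. So for some $i<j$, the structures $P_i$ and $P_j$ satisfy the same sentences up to the quantifier rank of $\theta$.

By Proposition~\ref{prop.split}(4), the orbit of $x\cup y$, for $x$ in $P_j$ and $y$ in $A\setminus P_j$, depends only on $y$ and on the colour of $x$. Record this dependence by relations on $A\setminus P_j$. Then $A$ and $P_i\cup(A\setminus P_j)$ arise, by the same quantifier-free definitions, from the disjoint unions of this structure with $P_j$ and with $P_i$. By the Feferman--Vaught theorem for disjoint unions~\cite{Mak}, both satisfy $\theta$. The second set omits $a_j$.
\end{proof}

From now on $A\subseteq E$ is finite, and colours are relative to $A$ unless stated otherwise.

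\begin{lemma}\label{lem.width}
There is a bounded $w$ such that $A$ and its singletons have rank at most $w$, and every $X\subseteq A$ of rank at most $w$ with $|X|\geq2$ has a partition into a bounded number of sets, at least two, of rank at most $w$.
\end{lemma}

\begin{proof}
Call $R\subseteq A\setminus X$ a \emph{test set} for $X$ if the colours in $X$ relative to $X\cup R$ are those relative to $A$. The rank of $X$ and the least size of a test set are bounded in terms of each other. Representatives of the colours of $X$ give a test set for $A\setminus X$. So, by Lemma~\ref{lem.rank}, there is $d$ such that all sets $A\cap W_{0m}$ and their complements have test sets of size at most $d$.

If $R$ is a test set for $X$ and $R'$ is one for $Z$, then $(R\cap Z)\cup R'$ is one for $X\cap Z$. Indeed, first replace the parameters outside $X$ by parameters in $R$, and then replace those outside $Z$ by parameters in $R'$.

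There is $n$ such that every set $R$ of size at least $n$ contains a frame with $m=2d+1$. Then $Z=A\cap W_{0d}$ and its complement each contain more than $d$ points of $R$. If $R$ is a test set for $X$, both $X\cap Z$ and $X\setminus Z$ therefore have smaller test sets. Let $w$ bound the rank of the sets that have a test set of size less than $n$. Given $X$ of rank at most $w$, split off one point. The remainder has a bounded test set, and we split it repeatedly as above.
\end{proof}

\begin{lemma}\label{lem.cut}
For every $r$ there is $\ell$, independent of $A$, with the following property. Let $Z_0\supseteq\dots\supseteq Z_\ell$ be subsets of $A$ of rank $r$ such that no map $C(Z_{s+1})\to C(Z_s)$ is bijective. Then there are $s<t$, a set $Y$ with $Z_s\subseteq Y\subseteq Z_0$, and fewer than $r$ partial tuples of $Z_t$ that represent all colours in $Y$.
\end{lemma}

\begin{proof}
By Ramsey's theorem, pass to a long subchain $U_1\supseteq\dots\supseteq U_n$ in which all maps $C(U_t)\to C(U_s)$ with $s<t$ have images of the same size $r'<r$. Choose a set $R$ of $r'$ partial tuples of $U_n$ with distinct colours in $U_1$. For $s<n$, their colours in $U_s$ are distinct, so they make up the image of $C(U_{s+1})$.

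Consider the sets $B\subseteq A$ that contain all entries of $R$. Call $B$ \emph{good} if there is $Y$ with $B\cap U_{n-1}\subseteq Y\subseteq B\cap U_1$ such that $R$ represents all colours in $Y$ relative to $B$. With predicates for $U_1$, $U_{n-1}$ and each entry of $R$, this is expressed by one of finitely many monadic second-order sentences, independently of $n$. If $A$ is not good, Lemma~\ref{lem.pump} therefore gives a set $B$ that is not good and whose size is bounded independently of $n$. For large $n$, it misses $U_s\setminus U_{s+1}$ for some $s\leq n-2$. But then $Y=B\cap U_s=B\cap U_{s+1}$ shows that $B$ is good. Hence $A$ is good.
\end{proof}

\subsection{Lowering the rank}

We \textbf{name} the colours of a set by numbering those of each domain $1,2,\dots$. Let $K$ act on $N$. A partition $(X_u)$ of $X$ is \textbf{$K$-regular} if it can be indexed by a subset of $N$, and the colours of its parts can be named, so that the following holds. For partial tuples $x_1,\dots,x_l$ with disjoint domains in distinct parts $X_{u_1},\dots,X_{u_l}$, the colour of their union in $X$ depends only on the $K$-orbit of $(u_1,\dots,u_l)$ and on the domains and numbers of their colours.

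\begin{proof}[Proof of Proposition~\ref{prop.embed}]
We prove the following by descending induction on $r\leq w$.
\begin{quote}
There is an arboreal group $K$, independent of $A$, such that every $X\subseteq A$ of rank at most $w$ with $|X|\geq2$ has a $K$-regular partition into at least two parts, each a singleton or of rank at most $r$.
\end{quote}
For $r=w$, use Lemma~\ref{lem.width} and a trivial group on a finite set. For $r=0$ and $X=A$, we get the proposition. Assume the statement for some $r\geq1$, and take $\ell$ from Lemma~\ref{lem.cut}.

\emph{A tree of partitions.} We build a finite rooted tree of subsets $X_v$, starting with a regular partition of $X$. An edge between two non-root vertices is \emph{singular} if its map on colours is not bijective. A non-root vertex is \emph{deep} if it has rank $r$ and there are $\ell$ singular edges above it. We partition again, regularly, every non-root set of rank $r$ that is neither deep nor a singleton. Put $C_v=C(X_v)$. Each internal vertex $v$ has a \emph{table}, which computes an element of $C_v$ from colours of distinct children with disjoint domains.

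\emph{Redistributing the points.} We keep the sets $C_v$ and the tables, but allow points to move. A \emph{filling} consists of
\begin{itemize}
\item a pruning of the tree that keeps the children of the root;
\item a partition of $X$ into possibly empty sets $X'_u$, indexed by the leaves of the pruning;
\item domain-preserving maps $\chi_u$ from the partial tuples of $X'_u$ to $C_u$.
\end{itemize}
For internal $v$, define $X'_v$ by taking unions and $\chi_v$ by the tables. We require that
\begin{itemize}
\item[(i)] at the root, $\chi$ gives the true colour in $X$;
\item[(ii)] $X'_v=X_v$ for the children of the root;
\item[(iii)] each leaf $u$ is deep, or $|X'_u|\leq1$, or $\chi_u$ takes fewer than $r$ values.
\end{itemize}
By (i), $\chi_v(x)$ determines the true colour of $x$ in $X'_v$, for every $v$. The original tree is a filling. Choose a filling with the fewest non-empty leaves.

We claim that on the branch to any deep leaf, some non-root set $X'_v$ has rank less than $r$. Suppose not. Then the maps $\chi_v$ identify the true colours along the branch with the sets $C_v$, compatibly with the edge maps. So Lemma~\ref{lem.cut} applies to a chain $Z_0\supseteq\dots\supseteq Z_\ell$ of non-root sets on the branch. It gives $Z_s\subseteq Y\subseteq Z_0$ and representatives in $Z_t=X'_v$.

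Make $v$ a leaf with set $Y$, and remove $Y$ from the other leaves. For a partial tuple $y$ of $Y$ with representative $\bar y$, let the new $\chi_v(y)$ be the old $\chi_v(\bar y)$. If $z$ lies in $X\setminus Y$, then $y\cup z$ and $\bar y\cup z$ have the same colour in $X$, so (i) still holds. Conditions (ii) and (iii) are clear. The non-empty set $Z_s\setminus Z_t$ was a union of sets at leaves, and these leaves are now empty. This contradicts minimality and proves the claim.

Prune at the highest non-root vertices $v$ for which $X'_v$ has rank less than $r$, and discard the empty ones. By (ii), (iii) and the claim, the leaves partition $X$ into at least two parts, each a singleton or of rank less than $r$.

\emph{Regularity.} Rename the sets $C_v$ from the top down, so that non-singular edges between non-root vertices act as the identity on names. For each child of an internal vertex, record its change of names, whether its edge is singular, and whether it is a leaf. For a leaf $u$, record also the map from the values of $\chi_u$ to the names of the true colours. There are boundedly many records, say $n$. Index the children by elements of $N\times\{1,\dots,n\}$, with the record as second coordinate. By Lemma~\ref{lem.tree}(3) and Proposition~\ref{prop.rosenstein}, the diagonal action of $K$ contains an arboreal group $K^*$.

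The \emph{kind} of an internal vertex consists of two pieces of data. The first is its table, written as a function of $K^*$-orbits and names. The second is the list of the maps on the first edge and on the singular edges of the path from the root to the vertex. There are boundedly many possible kinds. Take one copy of $K^*$ for each, the atoms being the ports recorded as leaves, and form their tree iteration. After contracting the vertices whose only child is internal, our tree is a term. So its leaves embed in the limit.

The orbit of a tuple of leaves determines the restriction of the term to these leaves. Hence it determines the relevant table entries at the vertices that survive in the restriction. The composite map along a deleted stretch of edges can be read from the list of the surviving vertex below it. The lists and records tell us which entries belong to the stretch, and all its other edges act as the identity. So the orbit and the values of the $\chi_u$ determine the colour in $X$. Finally, the records at the leaves give, for each true colour, a value of $\chi_u$ taken by a partial tuple of that colour. The partition is therefore regular for the iteration.
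\end{proof}

\section{Closed supergroups of an arboreal group}\label{s.super}

Let $K$ be arboreal on $E$, and let $G\geq K$ be closed. By Lemma~\ref{lem.tree}, Section~\ref{s.split} applies to $G$. A run for $K$ is a run for $G$, so the size of a set needed to find a frame is bounded in terms of $K$ alone.

\begin{lemma}\label{lem.galois}
There is $h$, depending only on $K$, such that for $|B|\leq47$ the pointwise stabilizer $G_B$ induces a group of order at most $h$ on the set of all $\approx_B$-classes of finite tuples.
\end{lemma}

\begin{proof}
The group $K_B$ is extremely amenable, so it fixes each class. Given $g\in G_B$, choose a map $f$ in the closure of $K_BgK_B$ that is canonical from $K_B$ to $K_B$. It acts on the classes as $g$ does. This action is determined by the action of $f$ on the $K_B$-orbits of tuples, and hence, by Lemma~\ref{lem.tree}(1), by its action on the $K_B$-orbits of triples.
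\end{proof}

\begin{proposition}\label{prop.finite}
There is $k$, depending only on $K$, such that $E$, equipped with the $G$-orbits of $k$-tuples, is a finitely bounded homogeneous structure with automorphism group $G$.
\end{proposition}

\begin{proof}
Let $A$ be a finite set. Prescribe a type of injections $A'\to E$ for each proper subset $A'$, compatibly with restriction. We show that at most one type of $A$ induces these when $|A|$ exceeds some $k$ depending only on $K$. Types are then determined by $k$-tuples. We also show that some type of $A$ induces them when $A$ is large enough, which gives finite boundedness.

Choose a frame $p$ in $A$ that omits at least two points and has $m=7\mu-1$. Take $\mu=h+2$ for uniqueness and $\mu=h+k+2$ for existence. Put $V_s=W_{7s,7s+6}$ for $0\leq s<\mu$. The prescribed types determine the set $x_s$ of the points of $A$ that must lie in $V_s$.

\emph{Case 1: some $x_s$ consists only of its seven frame points $q$.} Let $a$ be the last of them, and $q^-$ the other six. In every realization, $q$ is a run over $A\setminus q$. By Lemma~\ref{lem.six}, the type of $A\setminus\{a\}$ determines that of $A$. For existence, realize $A\setminus\{a\}$. Then $q^-$ is a run over $A\setminus q$, and we extend this run by one point. By Lemma~\ref{lem.six} again, the result has the prescribed type on every proper subset containing $q$, and so on all $k$-tuples.

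\emph{Case 2: every $x_s$ has a point outside $p$.} Realize $px_0\cdots x_h$. Let $\Gamma$ be the group of automorphisms of $\MM$ fixing $p$. It acts on the types of tuples of $W_{0m}$ over the complement of $W_{0m}$. Let $\Gamma_s$ be the stabilizer of the type of $x_s$.

By Proposition~\ref{prop.split}(3), such types are determined over a countable subset of the complement. By item~(2), the type of $x_s$ is therefore realized in $V_0$. By item~(3) again, it is fixed by every element of $\Gamma$ that fixes all $\approx_{p_{0,6}}$-classes. So $\Gamma_0\cap\dots\cap\Gamma_h$ has index at most $h$, and there is $s\leq h$ with $\Gamma_s\supseteq\Gamma\cap\bigcap_{t<s}\Gamma_t$. Put
\[
A_1=(A\setminus x_s)\cup p,\qquad A_2=p\cup x_0\cup\dots\cup x_s.
\]
Let $A_2\subseteq A'\subseteq A$. We claim that two injections of $A'$ with the prescribed types on $A'\cap A_1$ and on $A_2$ have the same type. We may assume that they agree on $A'\cap A_1$, and that the first is the chosen realization on $A_2$. An automorphism taking the first image of $A_2$ to the second lies in $\Gamma$ and in each $\Gamma_t$ with $t<s$, and hence in $\Gamma_s$. So the two images of $x_s$ have the same type over the complement of $W_{0m}$. By Proposition~\ref{prop.split}(4), they have the same type over the complement of $V_s$, which contains the image of $A'\setminus x_s$. This proves the claim.

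Taking $A'=A$ gives uniqueness. For existence, realize $A_1$ and $A_2$ so that they agree on their intersection. The union is injective, because $A_2\setminus A_1$ lands inside $V_s$ and $A_1\setminus A_2$ lands outside it. By the claim, it has the prescribed type on every proper subset containing $A_2$. Since $|A\setminus A_2|>k$, this covers all $k$-tuples.
\end{proof}

\section{Proof of the main theorem}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
(1) A group containing an arboreal group has at most exponential profile, by Lemma~\ref{lem.tree}. Conversely, suppose that the profile of $G$ is bounded by an exponential. Take $n_0$ from Lemma~\ref{lem.local}, and put $k=n_0+2$. By that lemma, every injection $f:E\to E$ that preserves the $G$-orbits of $k$-tuples satisfies
\begin{equation}\label{eq.reflect}
c\not\approx_Ac'\ \Longrightarrow\ f(c)\not\approx_{f(A)}f(c')
\end{equation}
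for all finite $A$ and all points $c,c'$.

\emph{Step 1: an arboreal model for the $k$-tuples.} Take $K$ and $N$ from Proposition~\ref{prop.embed}. There are finitely many maps from the $K$-orbits to the $G$-orbits of $k$-tuples, so one such map serves for all finite $A\subseteq E$. Through it, each $k$-tuple of $N$ is assigned a $G$-orbit. Call an injection between subsets of $N$ or $E$ \emph{faithful} if it preserves the $G$-orbits assigned to $k$-tuples.

By König's lemma and oligomorphy, there is a faithful injection $E\to N$. Apply Lemma~\ref{lem.generic} to its image to get $L\subseteq N$. By König's lemma again, there are faithful injections $E\to L$ and $\iota:L\to E$. By Lemma~\ref{lem.tree}(2) and Proposition~\ref{prop.rosenstein}, $K[L]$ contains an arboreal group $H$. It is extremely amenable, so by Theorem~\ref{thm.canon} we may take $\iota$ canonical from $H$ to $G$.

\emph{Step 2: a homogeneous subset.} This step follows~\cite{MP}. Consider the maps $L\to L$ that are canonical from $H$ to $H$ and that agree, on each finite set, with $j\iota$ for some faithful $j:E\to L$. They are closed under composition. One of them is obtained by applying Theorem~\ref{thm.canon} to any $j\iota$: indeed, for $\beta\in H$, the map $\iota\beta$ agrees on each finite set with $g\iota$ for some $g\in G$.

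A suitable power $\phi$ of this map acts idempotently on the finite set of $H$-orbits of triples. By Lemma~\ref{lem.tree}(1), $\phi$ then preserves the $H$-orbit of every tuple that has a translate in $\phi(L)$. The finite sets with a translate in $\phi(L)$ therefore form an amalgamation class, because $\phi(F_1\cup F_2)$ is an amalgam of $F_1$ and $F_2$. Realize its Fraïssé limit as a subset $L'\subseteq L$. Then $H$-conjugate tuples of $L'$ are $H[L']$-conjugate. So $H[L']$ is oligomorphic, and it is a tree group.

\emph{Step 3: no type is lost.} Let $F$ be a finite tuple of $L'$, and put $A=\iota F$. Let $c_1,\dots,c_s\in E$ represent the $\approx_A$-classes of points. Choose a faithful $j$ such that $j\iota=\phi$ on $F$, and put $d_i=\phi jc_i$. By~\eqref{eq.reflect}, applied to $\iota\phi j$, the points $\iota d_i$ are pairwise inequivalent over $\iota\phi^2F$.

The tuple $(\phi^2F,d_1,\dots,d_s)$ lies in $\phi(L)$, and $\phi^2F$ is $H$-conjugate to $F$. By homogeneity, this tuple is $H$-conjugate to some tuple $(F,d'_1,\dots,d'_s)$ of $L'$. Since $\iota$ is canonical, the $s$ points $\iota d'_i$ are pairwise inequivalent under $\approx_A$. So they meet every class.

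Thus $\iota(L')$ realizes every type of a point over each of its finite subsets. By back-and-forth, it is isomorphic to $M$. Since $\iota$ is canonical, $H[L']$ acts on it by automorphisms. Hence $G$ contains a tree group, and by Proposition~\ref{prop.rosenstein} it contains an arboreal group.

(2) Arboreal groups have both properties, by Proposition~\ref{prop.ramsey} and Lemma~\ref{lem.tree}. Conversely, let $G$ have both, and take an arboreal $K\leq G$ by (1). Apply Theorem~\ref{thm.canon} to the identity, from $G$ to $K$. We get an injection $f$ that preserves $G$-orbits and sends $G$-conjugate tuples to $K$-conjugate tuples. So two tuples are $G$-conjugate if and only if their images are $K$-conjugate, and $f$ identifies $G$ with $K[f(E)]$. By Lemma~\ref{lem.tree}(2), $G$ is a tree group. By Proposition~\ref{prop.rosenstein}, it is arboreal.

(3) By Proposition~\ref{prop.finite}, a closed group containing an arboreal group $K$ is the automorphism group of a finitely bounded homogeneous structure. It is determined by a partition of the finite set of $K$-orbits of $k$-tuples, where $k$ depends only on $K$.
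\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
The first two statements follow directly from the Main Theorem. For the last, let $F_K$ be the series counting the orbits of an arboreal group $K$ on finite sets, with one variable for each orbit on points. We show by induction that $F_K$ is algebraic. Direct products multiply these series.

Consider an iteration of groups $K_i$, where $K_i$ has $h_i$ orbits of holes. Each $K_i$ preserves the left-to-right order of its tree, so roots have no non-trivial symmetries. The series $T=F_K-1$ that counts terms therefore satisfies
\[
T=\sum_i\bigl(F_{K_i}(\mathbf z,T)-1-h_iT\bigr),
\]
where $T$ is substituted for the variable of each orbit of holes. The right-hand side is an algebraic power series in $(\mathbf z,T)$. It vanishes at the origin, and so does its derivative in $T$. By the implicit function theorem for algebraic power series, $T$ is algebraic. Setting all variables equal to $z$ gives the generating series of the profile.
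\end{proof}

\end{document}
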